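\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\Homeo}{\mathrm{Homeo}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\sm}{\mathrm{sm}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\lra}{\longrightarrow}

\theoremstyle{plain}
\newtheorem{MainThm}{Theorem}
\renewcommand{\theMainThm}{\Alph{MainThm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
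\numberwithin{equation}{section}

\title{The Alexander trick for all contractible manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The compactly supported homeomorphisms of any contractible manifold, relative to its boundary, form a weakly contractible group. If the manifold is compact then this group is contractible. There is no restriction on the dimension. Both statements come from a uniqueness theorem for embeddings which are prescribed near an end.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Contractible manifolds}
For a topological manifold $M$ and a compact set $A\subset M$, write $\Homeo_A(M)$ for the group of homeomorphisms which are the identity on $\partial M$ and outside $A$, with the compact-open topology. Write $\Homeo_c(M)$ for the colimit of these groups. When $M$ is compact this is the usual group $\Homeo_\partial(M)$. Our main result is the following.

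\begin{MainThm}\label{thm:A}
Let $M$ be a contractible topological manifold of any dimension $d$, compact or not.
\begin{enumerate}[(i)]
\item The group $\Homeo_c(M)$ is weakly contractible.
\item If $M$ is compact, then $\Homeo_\partial(M)$ is contractible.
\end{enumerate}
\end{MainThm}

For the disc this is Alexander's theorem \cite{Alexander}. Galatius and Randal-Williams \cite[Theorem A]{GRW} proved weak contractibility for compact $M$ of dimension $d\geq 6$, and Krannich and Kupers \cite{KK} extended this to $d=5$. For compact $M$ of dimension $4$, path-connectedness is a case of a theorem of Orson and Powell \cite{OP}.

Theorem \ref{thm:A} differs from these results in two ways besides the range of dimensions. First, part (i) assumes nothing about $M$ at infinity. It cannot be obtained from the compact case by passing to a colimit, since in each dimension $d\geq 4$ there are contractible manifolds which are not exhausted by compact contractible ones (Example \ref{ex}). Second, part (ii) gives the full conclusion of the Alexander trick: an isotopy from each homeomorphism to the identity which depends continuously on the homeomorphism. This does not follow from weak contractibility by Whitehead's theorem, as one does not know beforehand that the group has the homotopy type of a CW complex.

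There is also a smooth statement, which for interiors of compact manifolds is due to \cite{GRW,KK}. By an \emph{open} manifold we mean a non-compact one without boundary.

\begin{MainThm}\label{thm:B}
Let $W$ be a smooth contractible open manifold of dimension $d\geq5$, and $D\subset W$ a smooth $d$-disc. Then $\Diff_\partial(D)\to\Diff_c(W)$ is a weak equivalence.
\end{MainThm}

This is false for $d=4$, even for interiors of compact manifolds \cite{KMPW}.

\subsection{Embeddings prescribed near an end}
Let $W$ be a contractible open manifold of dimension $d\geq4$. It has a smooth structure, by \cite[Essay IV]{KS} for $d\geq5$ and \cite[Section 8.2]{FQ} for $d=4$, and we fix one. Fix also a smooth $d$-disc $D\subset W$, and let $W^\circ$ be the complement of its centre.

A \emph{tail} of $W$ is a subset $E=W\setminus\Int A$, where $A$ is a compact connected smooth codimension zero submanifold with connected boundary and $D\subset\Int A$. Tails are connected. Since $W$ has one end and $H_1(W)=0$, every neighbourhood of infinity contains a tail.

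\begin{definition}
Let $N$ be a smooth $d$-manifold without boundary which contains a tail of $W$ as a smooth submanifold and a closed subset. We call $N$ \emph{admissible} if $\pi_1(E)\to\pi_1(N)$ is trivial for some tail $E\subset N$.

Let $\cE(N)$ be the colimit, over the tails $E\subset N$, of the spaces of topological embeddings $W^\circ\to N$ which are the identity on $E$, each with the compact-open topology. Define $\cE^\sm(N)$ in the same way using smooth embeddings and the $C^\infty$-topology.
\end{definition}

As $W^\circ$ is simply connected, $\cE(N)$ is empty unless $N$ is admissible.

\begin{MainThm}\label{thm:C}
If $d\geq4$ and $N$ is admissible, then $\cE(N)$ is weakly contractible. If $d\geq5$ then so is $\cE^\sm(N)$.
\end{MainThm}

For $W$ the interior of a compact smooth manifold, the smooth statement is the simply connected case of the theorem on one-sided $h$-cobordisms in \cite[Theorem C]{GRW} and \cite{KK}.

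The main step in our proof is to show that the poset of spheres in $N$ which cut off the end is contractible. From the second proof in \cite{GRW} we take the ideas of using a complex of disjoint systems of $2$-discs which kill the fundamental group of the end, and of doing surgery on their boundaries. Unlike there, our discs are allowed to pass back through the tail, which makes them easy to separate even when $d=4$. We repair the resulting damage to the tail by Casson's finger moves \cite{Casson}, using the solvability of Milnor's link group \cite{Milnor} in the spirit of Freedman and Teichner \cite{FT}. The spheres are then provided by Quinn's thin $h$-cobordism theorem \cite{QuinnI,QuinnIII}. Only its simply connected form is needed, so no hypothesis on fundamental groups appears in dimension four. Section \ref{sec:cons} contains some applications.

\subsection{Proof of Theorems \ref{thm:A} and \ref{thm:B}, using Theorem \ref{thm:C}}

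Restricting diffeomorphisms to $W\setminus\Int D$ gives a fibration with total space $\Diff_c(W)$ and fibre $\Diff_\partial(D)$. Its base is weakly equivalent to $\cE^\sm(W)$, because $W^\circ$ is obtained from $W\setminus\Int D$ by adding an open collar. This proves Theorem \ref{thm:B}. For Theorem \ref{thm:A} we need more, as Theorem \ref{thm:C} only concerns families over CW complexes.

\begin{proposition}\label{prop:null}
If $d\geq4$ and $A\subset W$ is compact, then the inclusion of $G=\Homeo_A(W)$ into $\Homeo_c(W)$ is nullhomotopic.
\end{proposition}

\begin{proof}
We first contract the restriction map $G\to\cE(W)$. Choose a tail $E$ disjoint from $A$. By Lemma \ref{lem:complex} below there is a finite disjoint union $K\subset W$ of smoothly embedded $2$-discs whose boundaries lie in $\Int E$ and normally generate $\pi_1(E)$. Let $K'$ be a disjoint parallel copy of $K$. Let $B\supset K$ and $B'\supset K'$ be open sets with disjoint compact closures. For each non-empty finite set $\sigma\subset G$ put
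\[
U=\Int E\cup B,\qquad N_\sigma=\Int E\cup\bigcup_{h\in\sigma}h(B'),
\]
and let $\widehat N_\sigma$ be obtained from the disjoint union of $U$ and $N_\sigma$ by identifying the two copies of $\Int E$. Every $h\in G$ is the identity on $E$, so no point of $\partial E$ lies in both $U$ and $N_\sigma$. Hence $\widehat N_\sigma$ is Hausdorff. The manifolds $U$, $N_\sigma$ and $\widehat N_\sigma$ are all admissible.

Let $\Delta^\sigma$ be the simplex with vertex set $\sigma$, and $\Delta^\sigma_+$ the cone on it, with cone point $*$. Choose $u\in\cE(U)$. By Theorem \ref{thm:C} and induction on the size of $\sigma$, there are maps
\[
\phi_\sigma:\Delta_+^\sigma\lra\cE(\widehat N_\sigma),
\]
compatible with inclusions of finite sets, which send $*$ to $u$ and $\Delta^\sigma$ into $\cE(N_\sigma)$.

For $h\in G$ the set $P_h=\{g\in G\mid g(\overline B)\cap h(\overline{B'})=\emptyset\}$ is an open neighbourhood of $h$. If $g\in\bigcap_{h\in\sigma}P_h$, then $g|_U$ and the inclusion of $N_\sigma$ glue to an embedding $\psi_g:\widehat N_\sigma\to W$. As $G$ is metrisable, it has a locally finite partition of unity $\lambda=(\lambda_h)$ with $\operatorname{supp}\lambda_h\subset P_h$. Consider
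\[
(g,t)\longmapsto\psi_g\circ\phi_\sigma\big((1-t)\cdot{*}+t\cdot\lambda(g)\big),\qquad \sigma=\{h\mid g\in\operatorname{supp}\lambda_h\}.
\]
The set $\sigma$ belonging to one element of $G$ may be used for all nearby elements, so this is a continuous map $G\times[0,1]\to\cE(W)$. It is a homotopy from $g\mapsto g\circ u$ to $g\mapsto\phi_\sigma(\lambda(g))\in\cE(N_\sigma)\subset\cE(W)$. The latter map is contracted by moving $\lambda(g)$ linearly to the vertex $\id\in G$.

As $\cE(W)$ is path-connected, we obtain a continuous family $e_{g,t}\in\cE(W)$ with $e_{g,0}=g|_{W^\circ}$ and with $e_{g,1}$ the inclusion. By construction, locally in $(g,t)$ these embeddings are the identity on a common tail.

Now consider the space over $G\times[0,1]$ whose fibre at $x=(g,t)$ consists of the homeomorphisms of $W$ which agree with $e_x$ on $W\setminus\Int D$. For $x$ near $x_0$ there are homeomorphisms $k_x$ of $W$, depending continuously on $x$, with $k_x\circ e_{x_0}=e_x$ on $W\setminus\Int D$. To find them, apply the Edwards--Kirby theorem \cite[Theorem 5.1]{EK} to $e_x\circ e_{x_0}^{-1}$ near the sphere $e_{x_0}(\partial D)$. This gives compactly supported homeomorphisms which agree with $e_x\circ e_{x_0}^{-1}$ on that sphere, and we use them to define $k_x$ on its compact side.

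Our space is therefore locally trivial over $G\times[0,1]$. Its fibres at $t=0$ are non-empty, so it is a principal $\Homeo_\partial(D)$-bundle. The fibre is contractible by Alexander's theorem and the base is metrisable, so there is a section $H_{g,t}$ \cite{Dold}. The supports of the $H_{g,t}$ are locally bounded, so $H$ is continuous as a map to $\Homeo_c(W)$. Finally, $g^{-1}H_{g,0}$ and $H_{g,1}$ lie in the contractible group $\Homeo_\partial(D)$. Thus $H_{-,0}$ is homotopic to the inclusion, and $H_{-,1}$ is nullhomotopic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
We may suppose that $d>0$. Put $W=\Int M$. Pushing in along a collar shows that each inclusion $\Homeo_A(M)\to\Homeo_c(M)$ factors up to homotopy through an inclusion $\Homeo_{A'}(W)\to\Homeo_c(W)$. For $d\geq4$ both parts now follow from Proposition \ref{prop:null}, taking $A=M$ for (ii).

For $d\leq3$ the theorem is a combination of classical results. A compact $M$ is a disc, by the Poincar\'e conjecture if $d=3$. If $d\leq2$ then $W\cong\bR^d$. If $d=3$ then $W$ is an increasing union of handlebodies $H$, by \cite{McMillan} and the Poincar\'e conjecture, and each $\Homeo_\partial(H)$ is weakly contractible \cite{Hatcher76,Hatcher83}.
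\end{proof}

\begin{remark}
For non-compact $M$ we do not show that the nullhomotopies of Proposition \ref{prop:null} can be assembled into a contraction of $\Homeo_c(M)$.
\end{remark}

\section{Systems of discs}\label{sec:discs}

In Sections \ref{sec:discs}--\ref{sec:proof} we assume that $d\geq4$ and that $N$ is admissible.

\begin{lemma}\label{lem:tails}
Let $E=W\setminus\Int A$ be a tail.
\begin{enumerate}[(i)]
\item The group $\pi_1(E)$ is normally generated by finitely many elements.
\item The group $H_{d-1}(E)$ is infinite cyclic, generated by $[\partial E]$. If $E'=W\setminus\Int A'$ is a smaller tail such that $A\to A'$ is nullhomotopic, then $H_j(E')\to H_j(E)$ is an isomorphism for $j=0,d-1$ and zero otherwise.
\item For each $r$ there is a tail $E'\subset E$ such that $\pi_1(E')$ maps into the $r$th derived subgroup of $\pi_1(E)$.
\end{enumerate}
\end{lemma}

\begin{proof}
As $W$ is simply connected, van Kampen's theorem shows that $\pi_1(\partial E)$ normally generates $\pi_1(E)$. Part (ii) follows from the natural isomorphisms $\widetilde H_j(E)\cong H_{j+1}(W,E)\cong H^{d-1-j}(A)$. All sufficiently small $E'$ satisfy the hypothesis of (ii), and applying it $r$ times with $j=1$ gives (iii).
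\end{proof}

A \emph{generic immersion} of a compact surface is a smooth immersion whose only multiple points are transverse double points in the interior. For $d\geq5$ it is an embedding. For $d=4$ we use two standard moves, neither of which is needed in higher dimensions.

\emph{Pushing off an edge.} Let two sheets meet transversely at $x$. Let $\alpha$ be an arc in the first sheet from $x$ to the boundary of the surface, passing through no other intersection point. Drag a small disc in the second sheet along $\alpha$ and past its end. This takes place in an arbitrarily small neighbourhood of $\alpha$, removes $x$, and creates no new intersections.

\emph{Finger moves.} Let $\alpha$ be an arc which meets a surface only in its two endpoints. Pushing the surface along $\alpha$ and through itself creates two double points. Removing a thin neighbourhood of $\alpha$ from the complement of the old surface does not change its fundamental group, and what is left lies in the complement of the new surface. In the new complement the meridians at the two ends of $\alpha$, joined along $\alpha$, commute \cite[Lecture I]{Casson}. By general position $\alpha$ may be chosen to miss any other given surfaces and curves.

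\begin{definition}
A \emph{disc system} for a tail $E$ is a non-empty finite disjoint union $K\subset N$ of smoothly embedded $2$-discs, whose boundary circles lie in $\Int E$ and normally generate $\pi_1(E)$. The interiors of the discs may meet $E$ in any way.

For an open set $U\supset E$, let $\cK_E(U)$ be the simplicial complex whose vertices are the disc systems for $E$ contained in $U$, and whose simplices are the finite sets of pairwise disjoint systems.
\end{definition}

\begin{lemma}\label{lem:complex}
If $\pi_1(E)\to\pi_1(U)$ is trivial, then $\cK_E(U)$ is contractible.
\end{lemma}

\begin{proof}
Choose disjoint circles in $\Int E$ which normally generate $\pi_1(E)$. Fill them by generically immersed discs in $U$, and push all double points off the edges. This gives a vertex.

Now let $K_1,\dots,K_m$ be distinct vertices, and let $K_0$ be a vertex in general position with respect to each of them. Choose parallel copies $K_i'$ disjoint from $K_i$, so close that $K_i\cup K_i'$ and $K_j\cup K_j'$ are disjoint whenever $K_i$ and $K_j$ are. We may arrange that the finite sets $K_0\cap K_i'$ are disjoint from each other and from $K_1\cup\dots\cup K_m$. Join their points to $\partial K_0$ by disjoint arcs in $K_0$ which miss $K_1\cup\dots\cup K_m$. Pushing the $K_i'$ off the edge of $K_0$ along these arcs gives disc systems $K_i''$ disjoint from $K_0$.

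If $\{K_i\}_{i\in\sigma}$ is a simplex then so is $\{K_i,K_i''\}_{i\in\sigma}$. The inclusion of the subcomplex spanned by the $K_i$ is therefore contiguous to the simplicial map $K_i\mapsto K_i''$, whose image lies in the star of $K_0$.
\end{proof}

We shall need to modify many disc systems at once. Fix a finite simplicial complex $\Lambda$ with vertex set $I$, and call two distinct vertices \emph{adjacent} if they span an edge.

\begin{definition}
A family $(U_i)_{i\in I}$ of open subsets of $N$ is \emph{independent} if there are a tail $E\subset\bigcap_iU_i$ and disc systems $K_i\subset U_i$ for $E$, such that $K_i\cap K_j=\emptyset$ whenever $i$ and $j$ are adjacent.

For a simplex $\sigma$ of $\Lambda$ put $U_\sigma=\bigcup_{i\in\sigma}U_i$; we use the same notation for other unions. If $T\subset N$ is open, the \emph{$\sigma$-restriction} of the family to $T$ is obtained by replacing $U_i$ with $U_i\cap T$ for $i\in\sigma$, leaving the other members unchanged.
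\end{definition}

The next two lemmas will be used to check that restrictions remain independent.

\begin{lemma}\label{lem:renew}
Let $(U_i)_{i\in I}$ be open sets, and $O\subset\bigcap_iU_i$ a connected open set containing a tail. Let $f_i:(K_i,\partial K_i)\to(U_i,O)$ be maps of finite disjoint unions of discs, whose images are disjoint for adjacent indices. Let $X_i=O\cup_{\partial K_i}K_i$ be obtained by attaching these discs abstractly, so that there is a map $X_i\to U_i$.
\begin{enumerate}[(i)]
\item Let $g_i:(L_i,\partial L_i)\to(X_i,O)$ be further maps of finite disjoint unions of discs, which together smoothly embed $\coprod_i\partial L_i$. Then the composites $L_i\to U_i$ are homotopic relative to their boundaries to smooth embeddings which are disjoint for adjacent indices.
\item If some tail $E\subset O$ has $\pi_1(E)\to\pi_1(X_i)$ trivial for all $i$, then $(U_i)$ is independent.
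\end{enumerate}
\end{lemma}

\begin{proof}
Make $g_i$ transverse to the centres of the discs of $K_i$. After a further homotopy, it sends finitely many disjoint subdiscs of $\Int L_i$ into $K_i$, and sends the closure $P_i$ of their complement into $O$. Every component of $P_i$ meets $\partial L_i$. Approximate the resulting map $\coprod_iL_i\to N$ by a generic immersion, so closely that $L_i$ still maps to $U_i$, that $P_i$ still maps to $O$, and that subdiscs with adjacent indices remain disjoint.

At an intersection between $L_i$ and $L_j$, with $i$ and $j$ adjacent, one of the sheets lies in $P_i$ or $P_j$, say in $P_i$. Push the other sheet off the edge $\partial L_i$ along an arc in $P_i$. This move takes place in $O$, so it preserves the three conditions just listed and can be repeated. When all such intersections are gone, push the self-intersections of each $L_i$ off its own edge. This proves (i).

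For (ii), choose disjoint links in $\Int E$, one for each $i$, each normally generating $\pi_1(E)$. Apply (i) to nullhomotopies of these links in the $X_i$.
\end{proof}

\begin{lemma}\label{lem:finger}
Let $E$ be a tail and $f:F\to N$ a generic immersion of a compact surface, transverse to $\partial E$ and with $f(\partial F)\cap\partial E=\emptyset$. For $i\in I$ let $\Gamma_i\subset\Int E\setminus f(F)$ be a link which normally generates $\pi_1(E)$. Then one can change $f$ to $f'$ by finitely many finger moves in $\Int E$, each joining a component of $f^{-1}(E)$ to itself, so that $O=\Int E\setminus f'(F)$ contains the $\Gamma_i$ and a tail $E'$ for which all the maps
\[
\pi_1(E')\lra\pi_1(O)/\langle\!\langle\Gamma_i\rangle\!\rangle
\]
are trivial. If $d\geq5$, no moves are needed.
\end{lemma}

\begin{proof}
Put $O_0=\Int E\setminus f(F)$. If $d\geq5$ then $\pi_1(O_0)\cong\pi_1(E)$ and we are done, so let $d=4$. By general position $\pi_1(O_0)\to\pi_1(E)$ is onto, and its kernel is normally generated by meridians $\mu_1,\dots,\mu_r$, one for each component of $f^{-1}(E)$. These therefore normally generate $\Pi_i=\pi_1(O_0)/\langle\!\langle\Gamma_i\rangle\!\rangle$. The quotient of $\Pi_i$ by all the relations
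\begin{equation}\label{eq:milnor}
[\mu_k,w\mu_kw^{-1}]=1,\qquad 1\leq k\leq r,\quad w\in\pi_1(O_0),
\end{equation}
is a product of $r$ abelian normal subgroups, so its $r$th derived subgroup is trivial.

By Lemma \ref{lem:tails}(iii), applied to a tail inside $O_0$, there is a tail $E''\subset O_0$ whose fundamental group dies in each of these quotients. By Lemma \ref{lem:tails}(i), finitely many of the relations \eqref{eq:milnor} suffice for this. Each of them is imposed by a finger move from the $k$th component to itself, along an arc representing $w$. Perform these moves, and let $E'\subset E''$ be a tail which misses their supports.
\end{proof}

Our first application shrinks an independent family away from a given surface.

\begin{lemma}\label{lem:avoid}
Let $(U_i)$ be independent and $\sigma$ a simplex. Let $f:F\to N$ be a generic immersion of a compact surface with $f(\partial F)\cap U_\sigma=\emptyset$. Then $f$ can be changed by a homotopy within $U_\sigma$ to a map $f'$ such that the $\sigma$-restriction of $(U_i)$ to $N\setminus f'(F)$ is independent.
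\end{lemma}

\begin{proof}
Choose $E$ and $K_i$ as in the definition of independence. Put $f$ in general position, and push it off the edges of the embedded surface $K_\sigma$. After a perturbation it is transverse to $\partial E$ and misses every $\partial K_i$. Apply Lemma \ref{lem:finger} with $\Gamma_i=\partial K_i$, using arcs which miss $K_\sigma$. Then apply Lemma \ref{lem:renew}(ii) to the restricted family, the set $O$, and the discs $K_i$.
\end{proof}

Our second application makes the family homotopically inessential. An \emph{end neighbourhood} is a connected smooth codimension zero submanifold of $N$ which is the union of a tail and a compact set, and whose boundary is non-empty and connected. Suppose that $U\subset N$ contains a tail $E$. A map from a path-connected space to $U$ is \emph{small} if it is trivial on $\pi_1$ and on $H_j$ for $j\neq0,d-1$, and its image on $H_{d-1}$ consists of multiples of $[\partial E]$.

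\begin{lemma}\label{lem:small}
Let $(U_i)$ be independent and $\sigma$ a simplex. There is an end neighbourhood $N'\subset U_\sigma$ such that $N'\to U_\sigma$ is small and the $\sigma$-restriction of $(U_i)$ to $\Int N'$ is independent.
\end{lemma}

\begin{proof}
We first construct a small map from an abstract complex. Choose $E$ and $K_i$ as in the definition of independence, so that each $X_i=\Int E\cup_{\partial K_i}K_i$ is simply connected. Choose tails $E_2\subset E_1\subset\Int E$ such that both inclusions are as in Lemma \ref{lem:tails}(ii). Choose disjoint links $\Gamma_i\subset\Int E_2$, each normally generating $\pi_1(E_2)$.

Each component $\gamma$ of $\Gamma_i$ bounds a $2$-chain $c_\gamma$ in $E_1$. It also bounds a singular disc in $X_i$, which by the Hurewicz theorem can be chosen homologous to $c_\gamma$. Lemma \ref{lem:renew}(i) turns these discs into disc systems $L_i\subset U_i$ for $E_2$, disjoint for adjacent indices. We claim that the map
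\[
X=E_2\cup_{\Gamma_\sigma}L_\sigma\lra U_\sigma
\]
is small, where the discs are attached abstractly. The space $X$ is simply connected. For $j\geq3$ the map $H_j(E_2)\to H_j(X)$ is onto, so Lemma \ref{lem:tails}(ii) deals with these degrees. Replacing each disc by the corresponding $c_\gamma$ shows that a $2$-cycle of $X$ is homologous in $U_\sigma$ to a cycle in $E_1$, and this bounds in $E$. The claim follows.

Next we replace $X$ by a subset of $U_\sigma$. Let $F$ be obtained from $L_\sigma$ by deleting a thin boundary collar, whose closure lies in $\Int E_2$. We may assume that $F$ is transverse to $\partial E_2$ and misses all the $\Gamma_i$. Apply Lemma \ref{lem:finger} to $E_2$, $F$ and the $\Gamma_i$, using arcs which miss the deleted collar and the $L_i$ with $i\notin\sigma$. This changes $F$ to $F'$, and changes $L_i$ to a family of immersed discs $L_i'\subset U_i$, with $L_i'=L_i$ for $i\notin\sigma$. Each finger joins a disc to itself, so the $L_i'$ are still disjoint for adjacent indices.

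Let $E_*$ be obtained from $E_2$ by deleting a thin open regular neighbourhood of $F'$. Then $\Int E_*$ contains the $\Gamma_i$, and its inclusion into $\Int E_2\setminus F'$ is a homotopy equivalence. Moreover $E_*$ meets $L_\sigma'$ precisely in a boundary collar. Hence the subset
\[
Y=E_*\cup L_\sigma'\subset U_\sigma
\]
is obtained from $E_*$ by attaching discs and then identifying pairs of interior points of these discs. Up to homotopy it is the wedge of the abstract complex $E_*\cup_{\Gamma_\sigma}L_\sigma$ with one circle for each double point. On the first summand the map to $U_\sigma$ factors up to homotopy through $X$. The two preimages of a double point lie in the same component of the part of $F$ in $E_2$. Thus each circle can be taken to map into $E_2$, and so is nullhomotopic in $U_\sigma$. It follows that $Y\to U_\sigma$ is small.

Let $N'$ be a regular neighbourhood of $Y$ in $U_\sigma$. The $\sigma$-restriction of $(U_i)$ to $\Int N'$ is independent, by Lemma \ref{lem:renew}(ii) applied to $\Int E_*$ and the $L_i'$. Choose a tail and disc systems which witness this. Away from them, delete a small ball from $N'$, and then tubes joining its boundary components. Such tubes exist because the boundary of the tail is connected. Now $\partial N'$ is non-empty and connected, and the other properties still hold.
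\end{proof}

\section{Spheres which cut off the end}\label{sec:spheres}

\begin{definition}
Let $\cC(N)$ be the poset, under inclusion, of topological codimension zero submanifolds $C\subset N$ such that $C$ is the union of a tail and a compact set, $\partial C$ is a bicollared $(d-1)$-sphere, and $C\cup_{\partial C}D^d$ is contractible. For $d\geq5$ let $\cC^\sm(N)$ be the subposet of those $C$ which are smooth submanifolds; if $d=5$ we also require $\partial C$ to be diffeomorphic to $S^4$.
\end{definition}

The goal of this section is the following.

\begin{proposition}\label{prop:key}
Let $(U_i)$ be independent and $\sigma$ a simplex. There is a $C\in\cC(N)$, contained in $U_\sigma$, such that the $\sigma$-restriction of $(U_i)$ to $\Int C$ is independent. If $d\geq5$ we may take $C\in\cC^\sm(N)$.
\end{proposition}

We need the thin $h$-cobordism theorem over an interval. Let $Q$ be a smooth $(d+1)$-manifold with boundary $\partial_0Q\sqcup\partial_1Q$, let $\tau:Q\to(0,1)$ be proper, and let $J\subset(0,1)$. One calls $Q$ a \emph{$(\delta,h)$-cobordism over $J$} if, for $i=0,1$, the set $\tau^{-1}(J)$ can be deformed in $Q$ into $\partial_iQ$, relative to $\partial_iQ$, along tracks whose images under $\tau$ have diameter less than $\delta$. One calls it \emph{$(\delta,1)$-connected over $J$} if, for each relative $2$-complex $(R,R')$ and map $R\to J$, every lift $R'\to Q$ extends to a map $R\to Q$ which is a lift to within $\delta$.

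\begin{theorem}[Quinn]\label{thm:quinn}
For each $d\geq4$ there is a $\delta>0$ with the following property. If $Q$ is a $(\delta,1)$-connected $(\delta,h)$-cobordism over $[\frac18,\frac78]$, then there is a topological embedding
\[
\big(\partial_0Q\cap\tau^{-1}[\tfrac38,\tfrac58]\big)\times[0,1]\lra\tau^{-1}[\tfrac14,\tfrac34]
\]
which is the inclusion at time $0$ and lands in $\partial_1Q$ at time $1$.
\end{theorem}

This is a special case of \cite[Theorem 2.7]{QuinnI} for $d\geq5$. For $d=4$ see \cite[Section 2.1]{QuinnIII} and \cite[Section 7.2]{FQ}. To verify its hypotheses we use the eventual Hurewicz theorem of \cite[Section 5]{QuinnI}, in the following form.

\begin{lemma}\label{lem:hurewicz}
For each $k$ there is an $m$ with the following property. Let $(X_0,Y_0)\to\dots\to(X_m,Y_m)$ be maps of pairs of connected CW complexes, each trivial on $\pi_1(X)$, on $\pi_1(Y)$ and on $H_*(X,Y)$. Then the composite is trivial on $\pi_j(X,Y)$ for $j\leq k$.
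\end{lemma}

\begin{proof}
By attaching $2$-cells, each map factors through a pair of simply connected spaces. Suppose that $j\geq2$ and that all composites of length $l$ factor through $(j-1)$-connected pairs of simply connected spaces. A composite of length $2l+1$ then factors through a map between two such pairs which is zero on $H_j$, and hence on $\pi_j$. Attaching cells, it factors through a $j$-connected pair of simply connected spaces.
\end{proof}

\begin{lemma}\label{lem:tower}
There is an $n$, depending only on $d$, with the following property. Let $N_0\supset\dots\supset N_n$ be end neighbourhoods, each in the interior of the previous one, and put $V_{[a,b]}=N_a\setminus\Int N_b$. Suppose that
\begin{enumerate}[(a)]
\item each inclusion $N_{b+1}\to\Int N_b$ is small, and
\item $V_{[a,b]}\to V_{[a-1,b+1]}$ is trivial on $\pi_1$ for $1\leq a<b<n$.
\end{enumerate}
Then there is a $C\in\cC(N)$ with $N_n\subset\Int C$ and $C\subset N_0$. If $d\geq5$ we may take $C\in\cC^\sm(N)$.
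\end{lemma}

\begin{proof}
We construct a cobordism from $S^{d-1}\times[0,n]$ to $V=V_{[0,n]}$, and show that Theorem \ref{thm:quinn} applies to it.

\emph{Step 1: the cobordism.} Choose tails $E_0\supset\dots\supset E_n$ in $\Int N_n$, each in the interior of the previous one, and put $A_b=W\setminus\Int E_b$. Choosing each one small enough in turn, we arrange that $A_b\to A_{b+1}$ is nullhomotopic, and that
\begin{equation}\label{eq:pi1}
N_a\setminus\Int E_b\lra N_{a-1}\setminus\Int E_{b+1}
\end{equation}
is trivial on $\pi_1$ for all $a\geq1$. The latter is possible by (a), as the source is a compact manifold.

Choose smooth functions $p:N\to\bR$ and $q:W\to\bR$, with $0,\dots,n$ as regular values, such that $N_a=\{p\geq a\}$ and $E_b=\{q\geq b\}$. Put
\begin{align*}
Z'&=\{(x,t)\in N\times[0,n]\mid t\leq p(x),\text{ and }q(x)\leq t\text{ if }x\in E_0\},\\
Z''&=\{(x,t)\in W\times[0,n]\mid q(x)\leq t\}.
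\end{align*}
Both are compact, and both have as a face the graph of $q$ over $E_0\setminus\Int E_n$. Let $Z$ be their union along this face. Let $Q$ be obtained from $Z$ by deleting $\Int D\times[0,n]\subset Z''$, and put $\tau(x,t)=t$. Over $(0,n)$ the space $Q$ is a smooth manifold. Its boundary is the part over $(0,n)$ of $\partial_0Q=\partial D\times[0,n]$ and of the graph $\partial_1Q$ of $p$, which we identify with $V$.

Let $J=[a,b]$ range over intervals with integer endpoints $1\leq a<b\leq n$, and let a subscript $J$ denote the part over $J$. For $V$ this agrees with the earlier notation. Call a system of groups $\Phi_J$ \emph{negligible} if there is a $c$, depending only on $d$, such that $\Phi_{[a,b]}\to\Phi_{[a-c,b+c]}$ is trivial whenever it is defined. In an exact sequence, a term between two negligible terms is negligible.

Projection to the first coordinate gives homotopy equivalences
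\[
Z'_J\simeq N_a\setminus\Int E_b,\qquad Z''_J\simeq A_b,\qquad Z'_J\cap Z''_J\simeq E_a\setminus\Int E_b.
\]
These spaces are connected, as is $V_J$, because tails and end neighbourhoods have connected boundaries. So $Q_J$ is connected, and $\pi_1(Q_J)\cong\pi_1(Z_J)$ is negligible by van Kampen's theorem and the choice of the $E_b$. Also $Q_J$ is orientable, since $N_1$ is orientable by (a).

\emph{Step 2: deformation to $\partial_0Q$.} By excision $H_*(Z_J,Z''_J)\cong H_*(N_a,E_a)$. The cokernel of $H_*(E_a)\to H_*(N_a)$ is negligible by (a). Its kernel vanishes in degree $0$. It also vanishes in degree $d-1$, since $\partial E_a$ has intersection number $\pm1$ with a proper ray from $\partial N_a$ to infinity. In the remaining degrees the kernel is negligible by Lemma \ref{lem:tails}(ii). Hence $H_*(Z_J,Z''_J)$ is negligible. So is $\widetilde H_*(Z''_J)$, and therefore so is
\[
H_*(Q_J,\partial_0Q_J)\cong H_*(Z_J,D\times J)\cong\widetilde H_*(Z_J).
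\]
By Lemma \ref{lem:hurewicz} the relative homotopy of $(Q_J,\partial_0Q_J)$ is negligible in degrees at most $d+1$.

Now induct over the skeleta of a triangulation whose simplices have $\tau$-diameter at most $1$. This gives a constant $c$, depending only on $d$, and a homotopy $h_s:Q\to Q$ relative to $\partial_0Q$, such that $h_0=\id$, each $h_s$ changes $\tau$ by at most $c$, and $h_1(Q_{[c,n-c]})\subset\partial_0Q$.

\emph{Step 3: deformation to $V$.} Put $B(J)=\partial_0Q\cup\tau^{-1}([0,n]\setminus(a,b))$. Lefschetz duality and excision give isomorphisms
\[
H_j(Q_J,V_J)\cong H^{d+1-j}(Q,B(J)),
\]
natural in $J$. If $J'=[a-c,b+c]$ lies in $[c,n-c]$, then $h_s(B(J'))\subset B(J)$ and $h_1(Q)\subset B(J)$. The map $H^*(Q,B(J))\to H^*(Q,B(J'))$ is then zero. Thus $H_*(Q_J,V_J)$ is negligible. By (b) so is $\pi_1(V_J)$. As in Step 2, and after increasing $c$, we obtain a deformation of $Q_{[c,n-c]}$ into $V$, relative to $V$, which changes $\tau$ by at most $c$.

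\emph{Step 4: the sphere.} None of these constants depends on $n$. So for large even $n$ the map $\tau/n$ satisfies the hypotheses of Theorem \ref{thm:quinn}; it is $(\delta,1)$-connected because the $Q_J$ are connected with negligible fundamental groups. The resulting embedding carries $\partial D\times\{n/2\}$ to a bicollared sphere $S\subset\Int V_{[1,n]}$.

Work with coefficients in $\bZ/2$. In $Q_{[c,n-c]}$ the sphere $S$ is homologous to $\partial D\times\{n/2\}$, which is homologous to $\partial N_{n/2}$ by way of $\tau^{-1}(n/2)$. By Step 3, $S$ is homologous to $\partial N_{n/2}$ in $V$. It therefore separates $\partial N_0$ from $\partial N_n$ in $V$. Let $C$ be the union of $N_n$ with the closed side of $S$ which meets it. As $V_{[0,1]}$ is connected, $C\subset N_1$.

Since $\partial C$ is a sphere, $C\to N_0$ is injective on $\pi_1$ and on $H_j$ for $j\leq d-2$. By (a) it follows that $\widehat C=C\cup_SD^d$ is $(d-2)$-connected. It is also an open manifold with one end, so $H_d(\widehat C)=0$ and $H_{d-1}(\widehat C)\cong H^1_c(\widehat C)=0$. Thus $\widehat C$ is contractible, and $C\in\cC(N)$.

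Finally, an open bicollar of $S$ inherits a smooth structure from $N$. For $d\geq6$ it is diffeomorphic to $S'\times\bR$, with $S'$ homeomorphic to $S^{d-1}$, by the product structure theorem \cite[Essay I]{KS}. For $d=5$ it is diffeomorphic to $S^4\times\bR$, since $\pi_4(\mathrm{Top}/\mathrm O)=0$ \cite[Essays IV, V]{KS}. Replacing $S$ by a slice of this product gives $C\in\cC^\sm(N)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:key}]
We construct a sequence as in Lemma \ref{lem:tower}, replacing $(U_i)$ by independent $\sigma$-restrictions as we go. Lemma \ref{lem:small} provides $N_0$. Suppose that $N_0,\dots,N_b$ have been chosen, and that the current family has $U_\sigma\subset\Int N_b$.

For each $1\leq a<b$ choose finitely many loops in $\Int V_{[a,b]}$ which normally generate its fundamental group. By (a) they bound discs in $\Int N_{a-1}$, and we make the union of all these discs generically immersed. By Lemma \ref{lem:avoid} we may modify the discs inside $\Int N_b$ and restrict the family so that $U_\sigma$ misses them. Lemma \ref{lem:small} then provides $N_{b+1}\subset U_\sigma$, and a further restriction to $\Int N_{b+1}$. Condition (a) holds by construction. Condition (b) holds because the discs chosen for $V_{[a,b]}$ now lie in $V_{[a-1,b+1]}$.

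After $n$ steps Lemma \ref{lem:tower} gives $C$. The $\sigma$-restriction of the original family to $\Int C$ contains the final family member by member, so it is independent.
\end{proof}

\section{Proof of Theorem \ref{thm:C}}\label{sec:proof}

We give the proof for $\cE$ and $\cC$. For $d\geq5$ it applies equally to $\cE^\sm$ and $\cC^\sm$, with the one change noted in the proof of Lemma \ref{lem:invariance}.

\begin{lemma}\label{lem:poset}
The poset $\cC(N)$ has contractible geometric realisation.
\end{lemma}

\begin{proof}
It is non-empty by Lemma \ref{lem:complex} and Proposition \ref{prop:key}, with $\Lambda$ a point. We show that the inclusion of any finite non-empty subposet $\cP$ is nullhomotopic.

Choose a tail $E$ contained in $\Int C$ for all $C\in\cP$. Each $C$ is simply connected, so $\cK_E(\Int C)$ and $\cK_E(N)$ are contractible by Lemma \ref{lem:complex}. By induction over simplices there is a map $f:|\cP|\to|\cK_E(N)|$ which sends the simplex $C_0\subset\dots\subset C_k$ into $|\cK_E(\Int C_k)|$. Choose a finite subcomplex $\Lambda\subset\cK_E(N)$ which contains the image of $f$ and in which $f$ is nullhomotopic.

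Write $(K_i)_{i\in I}$ for the vertices of $\Lambda$. Let $U_i$ be the intersection of those $\Int C$, with $C\in\cP$, which contain $K_i$; the empty intersection is $N$. This family is independent. List the simplices of $\Lambda$ in order of non-increasing dimension. For each simplex $\sigma$ in turn, apply Proposition \ref{prop:key} to the current family to obtain $C(\sigma)\in\cC(N)$, and then replace the family by its $\sigma$-restriction to $\Int C(\sigma)$.

A proper face $\rho$ of $\sigma$ is treated after $\sigma$, so $C(\rho)\subset C(\sigma)$. Thus $\sigma\mapsto C(\sigma)$ defines a map $g:|\Lambda|\to|\cC(N)|$, using the barycentric subdivision. If $C\in\cP$ and $\sigma$ lies in $\cK_E(\Int C)$, then $C(\sigma)\subset C$ by the choice of the $U_i$. Hence both $g\circ f$ and the inclusion of $|\cP|$ send the simplex $C_0\subset\dots\subset C_k$ into the cone $|\cC(N)_{\leq C_k}|$. They are therefore homotopic, and $g\circ f$ is nullhomotopic.
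\end{proof}

\begin{lemma}\label{lem:invariance}
If $N'\subset N$ is an admissible open subset, then $\cE(N')\to\cE(N)$ is a weak equivalence.
\end{lemma}

\begin{proof}
Since $\cC(N')$ is non-empty, it is enough to show that $\cE(\Int C)\to\cE(N)$ is a weak equivalence for every admissible $N$ and every $C\in\cC(N)$.

Let $C,C'\in\cC(N)$ with $C\subset\Int C'$. Capping off both boundary components of $C'\setminus\Int C$ gives a closed connected summand of a contractible manifold, hence a homotopy sphere. By the Poincar\'e conjecture and the annulus theorem (see \cite{FQ} for $d=4$), $C'\setminus\Int C$ is a cylinder. In the smooth case it is a smooth cylinder: this follows from the $h$-cobordism theorem if $d\geq6$, and from the fact that every homotopy $5$-sphere is diffeomorphic to $S^5$ if $d=5$. So $\Int C\to\Int C'$ is an isotopy equivalence relative to a tail, and induces a weak equivalence on $\cE$. The same holds for any $C\subset C'$, by comparing both with a slightly smaller copy of $C$.

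Let $\cE(N;C)\subset\cE(N)$ be the open set of those $e$ with $e(W\setminus\Int D)\subset\Int C$. Precomposing with a radial isotopy which compresses $W^\circ$ into $W\setminus\Int D$ shows that $\cE(\Int C)\to\cE(N;C)$ is a weak equivalence.

For fixed $e$, the poset of those $C$ with $e\in\cE(N;C)$ is non-empty and downward directed. Indeed, any finite set of its members has a lower bound $e(W\setminus\Int D')$, with $D'$ a slightly smaller concentric disc. By \cite[Theorem A.3.1]{Lurie} it follows that
\[
\operatorname*{hocolim}_{C\in\cC(N)}\cE(N;C)\lra\cE(N)
\]
is a weak equivalence. All maps in this diagram are weak equivalences, and the indexing poset is contractible by Lemma \ref{lem:poset}. So each term maps to the homotopy colimit by a weak equivalence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Let $E\subset N$ be a tail, and $\Gamma\subset\Int E$ a framed link which normally generates $\pi_1(E)$. Let $N_\Gamma$ and $E_\Gamma$ be the results of surgery along $\Gamma$ on $N$ and on $\Int E$. Then $E_\Gamma$ is simply connected, and $N\setminus\Gamma$ is the complement in $N_\Gamma$ of the belt spheres. We have open inclusions of admissible manifolds
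\begin{equation}\label{eq:zigzag}
N\supset N\setminus\Gamma\subset N_\Gamma\supset E_\Gamma,
\end{equation}
which by Lemma \ref{lem:invariance} all induce weak equivalences on $\cE$. The last term does not depend on $N$. It therefore suffices to treat $N=W^\circ$, in which case $\cE(N)$ contains the identity.

Let $(e_s)_{s\in S^k}$, with $k\geq0$, be a family in $\cE(N)$. By compactness all $e_s$ are the identity on some tail $E$, which we use in \eqref{eq:zigzag}. Then $e_s$ restricts to a self-embedding of $N\setminus\Gamma$, and this extends by the identity of $E_\Gamma$ to a self-embedding $\bar e_s$ of $N_\Gamma$.

Choose $u\in\cE(N\setminus\Gamma)$ which lies in the path component of the identity in $\cE(N)$. Choose $v\in\cE(E_\Gamma)$ which lies in the path component of $u$ in $\cE(N_\Gamma)$. In $\cE(N_\Gamma)$ the family $e_s\circ u$ is homotopic to $\bar e_s\circ v$, which is constant and equal to $v$. By Lemma \ref{lem:invariance} the family $e_s\circ u$ is already nullhomotopic in $\cE(N\setminus\Gamma)$, and hence in $\cE(N)$. There it is homotopic to $(e_s)$.
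\end{proof}

\section{Consequences for discrete groups and for fillings}\label{sec:cons}

Mather \cite{Mather} proved that $\Homeo_c(\bR^d)$ is acyclic as a discrete group. Theorem \ref{thm:A} shows that this only depends on $\bR^d$ being contractible.

\begin{corollary}
For every contractible open manifold $W$, the discrete group underlying $\Homeo_c(W)$ is acyclic.
\end{corollary}

\begin{proof}
By the Mather--Thurston theorem \cite{Thurston,McDuff}, applied to an exhaustion of $W$ by interiors of compact manifolds, the classifying spaces of the discrete and the topological group have the same homology. The latter is weakly contractible by Theorem \ref{thm:A}(i).
\end{proof}

The existence part of Theorem \ref{thm:C} implies that a contractible open manifold is determined by its end. Ancel and Guilbault \cite{AG} prove a related statement for manifolds of dimension at least $5$ which admit $\mathcal Z$-compactifications.

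\begin{corollary}\label{cor:filling}
Let $W$ and $W'$ be contractible open manifolds of dimension $d\geq4$. Any homeomorphism between closed neighbourhoods of infinity in $W$ and $W'$ agrees outside a compact set with a homeomorphism $W\to W'$.
\end{corollary}

\begin{proof}
Use the given homeomorphism to regard the small tails $E$ of $W$ as subsets of $W'$, and let $N$ be the complement of a point in $W'$. The smooth structure of a sufficiently small tail extends over $N$. For $d=4$ this follows from \cite[Section 8.2]{FQ}. For $d\geq5$ it follows from smoothing theory, because $\operatorname{colim}_EH^*(N,E)$ vanishes with all coefficients, by duality. Theorem \ref{thm:C} now gives an $e\in\cE(N)$. The complement of $e(W\setminus D)$ in $W'$ is a compact contractible manifold bounded by a sphere, so it is a disc. We extend $e|_{W\setminus\Int D}$ by coning.
\end{proof}

Theorem \ref{thm:A}(ii) gives a continuous substitute for coning off homeomorphisms of a sphere.

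\begin{corollary}
For every compact contractible manifold $M$, the restriction map $\Homeo(M)\to\Homeo(\partial M)$ is a trivial bundle with contractible fibre. In particular it has a continuous section and is a homotopy equivalence.
\end{corollary}

\begin{proof}
For $d\leq3$ the manifold is a disc, so let $d\geq4$. The map is onto, by Corollary \ref{cor:filling} applied to product homeomorphisms of a collar. It has local sections, constructed in a collar using the local contractibility of $\Homeo(\partial M)$ \cite{EK}. So it is a principal bundle with contractible fibre over a metrisable space, and is trivial by \cite{Dold}.
\end{proof}

We end by showing that Theorem \ref{thm:A}(i) covers manifolds which cannot be reached from the compact case.

\begin{example}\label{ex}
Let $P$ be obtained from the Whitehead manifold by deleting a thin open tubular neighbourhood of a proper ray. Then $P$ is contractible, has boundary $\bR^2$, embeds in $S^3$, and is not simply connected at infinity. For $d\geq4$ put
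\[
W=\partial(P\times D^{d-2})=(P\times S^{d-3})\cup(\partial P\times D^{d-2}).
\]
This is a contractible open $d$-manifold. The projection $W\to P$ is proper, and induces an isomorphism on $\pi_1$ over each connected open set which meets $\partial P$. So $W$ is not simply connected at infinity. It also has arbitrarily small neighbourhoods of infinity $U$ whose fundamental groups are those of open subsets of $S^3$.

Such a group has no non-trivial finitely generated perfect subgroup. Indeed, a finitely generated subgroup is finitely presented \cite{Scott}, so it embeds in the fundamental group of a compact $3$-dimensional submanifold of $S^3$, and these groups are locally indicable \cite{HS}.

Suppose that $\Delta\subset W$ is a compact contractible codimension zero submanifold, which we may take to have bicollared boundary, with $W\setminus\Int\Delta\subset U$. Then $\pi_1(W\setminus\Int\Delta)$ is normally generated by the image of the finitely generated perfect group $\pi_1(\partial\Delta)$, so it maps trivially to $\pi_1(U)$. An exhaustion of $W$ by such $\Delta$ would therefore make $W$ simply connected at infinity. Hence no such exhaustion exists.
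\end{example}

\begin{thebibliography}{KMPW24}

\bibitem[Ale23]{Alexander} J. W. Alexander, \emph{On the deformation of an $n$-cell}, Proc. Nat. Acad. Sci. USA \textbf{9} (1923), 406--407.

\bibitem[AG99]{AG} F. D. Ancel and C. R. Guilbault, \emph{$\mathcal Z$-compactifications of open manifolds}, Topology \textbf{38} (1999), 1265--1280.

\bibitem[Cas86]{Casson} A. J. Casson, \emph{Three lectures on new infinite constructions in $4$-dimensional manifolds}, \`A la recherche de la topologie perdue, Progr. Math. 62, Birkh\"auser, 1986.

\bibitem[Dol63]{Dold} A. Dold, \emph{Partitions of unity in the theory of fibrations}, Ann. of Math. \textbf{78} (1963), 223--255.

\bibitem[EK71]{EK} R. D. Edwards and R. C. Kirby, \emph{Deformations of spaces of imbeddings}, Ann. of Math. \textbf{93} (1971), 63--88.

\bibitem[FQ90]{FQ} M. H. Freedman and F. Quinn, \emph{Topology of $4$-manifolds}, Princeton University Press, 1990.

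\bibitem[FT95]{FT} M. H. Freedman and P. Teichner, \emph{$4$-manifold topology I: Subexponential groups}, Invent. Math. \textbf{122} (1995), 509--529.

\bibitem[GRW23]{GRW} S. Galatius and O. Randal-Williams, \emph{The Alexander trick for homology spheres}, arXiv:2308.15607.

\bibitem[Hat76]{Hatcher76} A. Hatcher, \emph{Homeomorphisms of sufficiently large $P^2$-irreducible $3$-manifolds}, Topology \textbf{15} (1976), 343--347.

\bibitem[Hat83]{Hatcher83} A. Hatcher, \emph{A proof of the Smale conjecture, $\Diff(S^3)\simeq\mathrm O(4)$}, Ann. of Math. \textbf{117} (1983), 553--607.

\bibitem[HS85]{HS} J. Howie and H. Short, \emph{The band-sum problem}, J. London Math. Soc. \textbf{31} (1985), 571--576.

\bibitem[KS77]{KS} R. C. Kirby and L. C. Siebenmann, \emph{Foundational essays on topological manifolds, smoothings, and triangulations}, Ann. of Math. Studies 88, Princeton University Press, 1977.

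\bibitem[KK24]{KK} M. Krannich and A. Kupers, \emph{$\infty$-operadic foundations for embedding calculus}, arXiv:2409.10991.

\bibitem[KMPW24]{KMPW} V. Krushkal, A. Mukherjee, M. Powell, and T. Warren, \emph{Corks for exotic diffeomorphisms}, preprint, 2024.

\bibitem[Lur17]{Lurie} J. Lurie, \emph{Higher algebra}, 2017.

\bibitem[Mat71]{Mather} J. N. Mather, \emph{The vanishing of the homology of certain groups of homeomorphisms}, Topology \textbf{10} (1971), 297--298.

\bibitem[McD80]{McDuff} D. McDuff, \emph{The homology of some groups of diffeomorphisms}, Comment. Math. Helv. \textbf{55} (1980), 97--129.

\bibitem[McM61]{McMillan} D. R. McMillan, Jr., \emph{Cartesian products of contractible open manifolds}, Bull. Amer. Math. Soc. \textbf{67} (1961), 510--514.

\bibitem[Mil54]{Milnor} J. Milnor, \emph{Link groups}, Ann. of Math. \textbf{59} (1954), 177--195.

\bibitem[OP22]{OP} P. Orson and M. Powell, \emph{Mapping class groups of simply connected $4$-manifolds with boundary}, arXiv:2207.05986.

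\bibitem[Qui79]{QuinnI} F. Quinn, \emph{Ends of maps, I}, Ann. of Math. \textbf{110} (1979), 275--331.

\bibitem[Qui82]{QuinnIII} F. Quinn, \emph{Ends of maps, III: Dimensions $4$ and $5$}, J. Differential Geom. \textbf{17} (1982), 503--521.

\bibitem[Sco73]{Scott} G. P. Scott, \emph{Finitely generated $3$-manifold groups are finitely presented}, J. London Math. Soc. \textbf{6} (1973), 437--440.

\bibitem[Thu74]{Thurston} W. Thurston, \emph{Foliations and groups of diffeomorphisms}, Bull. Amer. Math. Soc. \textbf{80} (1974), 304--307.

\end{thebibliography}

\end{document}
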